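\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\acl}{acl}
\DeclareMathOperator{\rk}{rk}
\newcommand{\CD}{\mathcal D}
\newcommand{\CK}{\mathcal K}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\sub}{\subseteq}
\newcommand{\sm}{\setminus}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\title{Strongly minimal expansions of\\ connected locally compact groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

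\begin{document}
\maketitle

\begin{abstract}
Over the real numbers, we remove o-minimality from the theorem of Eleftheriou, Hasson and Peterzil on strongly minimal groups, and we find the exact level of the Borel hierarchy at which that theorem fails:
\smallskip

\noindent{\bf Theorem.} Let $G$ be a connected locally compact group of finite dimension, and $\CD$ a strongly minimal expansion of $G$ whose atomic relations are both $F_\sigma$ and $G_\delta$. If $\CD$ is not locally modular, then $G$ is a one-dimensional complex algebraic group and the $\CD$-definable sets are exactly the constructible ones.

In contrast, for every $n\ge 1$ there is a $G_\delta$ set $C\sub\R^n\times\R^n$ such that $\la\R^n;+,C\ra$ is strongly minimal, is not locally modular, and interprets no infinite field.
\end{abstract}

\section{Introduction}

\subsection{Zilber's conjecture in o-minimal structures}

Zilber conjectured that a strongly minimal structure which is not locally modular interprets an algebraically closed field. Hrushovski \cite{Hr1} disproved this, and showed in \cite{Hr2} that even when there is a field, it need not be pure. The conjecture has nevertheless been confirmed for many structures that live inside a tame geometry, for instance for those interpretable in algebraically closed fields \cite{Ca1,CHY}. For o-minimal geometry, Eleftheriou, Hasson and Peterzil proved the following, building on \cite{PS} and \cite{HK}.

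\begin{fact}[{\cite{EHP}}]\label{EHP}
Let $G$ be a $2$-dimensional group definable in an o-minimal expansion $\mathcal M$ of a real closed field. Let $\CD$ be a strongly minimal, non-locally modular expansion of $G$ by $\mathcal M$-definable relations. Then $\CD$ interprets an algebraically closed field $K$, and a $\CD$-definable isomorphism of $G$ with a one-dimensional $K$-algebraic group identifies the $\CD$-definable sets with the $K$-constructible sets.
\end{fact}

The assumption on the dimension is now known to be automatic, by Hasson, Onshuus and Peterzil \cite{HOP} in dimension $1$ and by Castle \cite{Ca2} in dimensions above $2$. See also \cite{CH}. All these results rely on an ambient structure whose definable sets have a good dimension theory. So does the axiomatic treatment in \cite{CHY}.

\subsection{Removing o-minimality}

We show that over the reals no tame ambient structure is needed. A topological condition on the \emph{atomic} relations is enough. A set is $\Delta^0_2$ if it is both $F_\sigma$ and $G_\delta$. In a metrizable space, this includes all boolean combinations of closed sets.

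\begin{theorem}\label{main}
Let $G$ be a connected locally compact group of finite topological dimension, for example a connected Lie group. Let $\CD=\la G;+,\ldots\ra$ be a strongly minimal expansion of $G$ whose atomic relations are $\Delta^0_2$.

If $\CD$ is not locally modular, then there is an isomorphism of topological groups from $G$ onto $\C$, $\C^\times$ or a complex elliptic curve, which identifies the $\CD$-definable sets with the constructible sets. In particular, $\CD$ is bi-interpretable with the field $\C$.
\end{theorem}

Hasson and Kowalski \cite{HK} treated functions on $\R^2$ that are definable in an o-minimal structure. We obtain their conclusion from continuity alone.

\begin{corollary}\label{cont}
Let $f:\R^n\to\R^n$ be continuous, and assume that $\la\R^n;+,f\ra$ is strongly minimal. Then either $f$ is affine, or $n=2$ and $f$ is linearly conjugate to a complex polynomial.
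\end{corollary}

Our second theorem shows that the class $\Delta^0_2$ is optimal.

\begin{theorem}\label{counter}
For every $n\geq1$ there is a $G_\delta$ set $C\sub\R^n\times\R^n$ such that $\la\R^n;+,C\ra$ is strongly minimal, is not locally modular, and interprets no infinite field.
\end{theorem}

We may replace $C$ by its complement. Thus neither ``$F_\sigma$'' nor ``$G_\delta$'' can be omitted from Theorem \ref{main}.

\begin{remark}
\begin{enumerate}
\item A group definable in an o-minimal expansion of $\R$ is a Lie group with finitely many components \cite{Pi1}. If it is strongly minimal, then it is divisible, hence connected. Its definable sets are finite unions of locally closed sets. So for such groups Theorem \ref{main} contains Fact \ref{EHP} and the dimension results of \cite{HOP,Ca2}. It says nothing about non-archimedean fields.
\item We use Fact \ref{EHP} only at the very end, for sets already known to be complex constructible.
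\item Nothing is assumed about the projections of the atomic relations. At the outset, the definable sets are only known to be Borel.
\end{enumerate}
\end{remark}

\subsection{The general strategy: from Baire category to complex algebraic geometry}

We work with those definable sets that happen to be $\sigma$-compact. In Section \ref{s-curves} we find among them a plane curve $C$ that meets each of its proper translates in a finite set. This already forces $G$ to be a Lie group.

In Section \ref{s-frontier} we prove that $\sigma$-compact plane curves have finite frontier. The idea of recognizing frontier points by counting intersections comes from \cite{PS}, and was developed in \cite{HK,EHP,Ca1,CHY}. We have no derivatives, so we use Brouwer degree in place of transversality.

In Section \ref{s-jac} we show that $\dim G\le2$, and that in dimension $2$ the branches of our curves are holomorphic. As in \cite{HK,EHP}, the Cauchy--Riemann equations come from positivity of Jacobian determinants. We apply this to convolutions of the branches with smooth kernels. In Section \ref{s-poles} we bound the number of poles, deduce that the curves are algebraic, and exclude dimension $1$. Theorem \ref{main} follows in Section \ref{s-main}.

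Section \ref{s-counter} proves Theorem \ref{counter}. It is independent of Sections \ref{s-curves}--\ref{s-main}.

\section{Preliminaries}

\subsection{Strongly minimal groups}

\emph{Definable} means definable in $\CD$ with parameters. We write $\rk$ for Morley rank and $\acl$ for algebraic closure. \emph{Degree} of a definable set means Morley degree. A \emph{plane curve} is a definable subset of $G^2$ of rank $1$. It is \emph{affine} if it is covered by finitely many cosets of definable subgroups of rank $1$. Strongly minimal groups are abelian \cite{Po}.

\begin{fact}[{\cite{HP}}, and quantifier elimination for abelian structures]\label{HP}
If a strongly minimal expansion of a group is locally modular, then every definable set is a boolean combination of cosets of definable subgroups. Conversely, if every atomic relation has this form, then the structure is locally modular.
\end{fact}

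\subsection{Topological facts}

We use the following standard results from \cite{Ke}: the Kuratowski--Ulam theorem; the Lusin--Novikov theorem, by which a Borel set with countable fibers has Borel projection; and the continuity of Borel homomorphisms between Polish groups. We also need the next two facts, from dimension theory \cite{HW} and from degree theory.

\begin{fact}\label{top}
Let $B\sub\R^k$ be a closed ball with center $b$, and let $\psi:B\to\R^k$ be continuous.
\begin{enumerate}
\item If $\psi$ is finite-to-one, then $\psi(B)$ has non-empty interior. Consequently, preimages under $\psi$ of closed nowhere dense sets are nowhere dense.
\item If $\psi$ is injective, then its degree at $\psi(b)$ is $\pm1$. Every continuous map uniformly close to $\psi$ has this same degree at all points close to $\psi(b)$, and therefore attains them.
\end{enumerate}
\end{fact}

\subsection{The setting}

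\textbf{Until the end of Section \ref{s-main}, $G$ and $\CD$ are as in Theorem \ref{main}, and $n=\dim G$.} We assume that the language is countable, and remove this assumption at the end of the proof. Then $\CD$ is $\aleph_1$-saturated, because $G$ is uncountable. We freely name countably many parameters.

By the structure theory of locally compact abelian groups \cite[Chapters 7, 8]{HM}, $G$ is second countable and divisible. Moreover, it is locally isomorphic to $\R^n\times P$ for some profinite group $P$. By strong minimality, the $k$-torsion of $G$ is finite for every $k\geq 1$.

\begin{lemma}\label{borel}
Every definable set is Borel, and every definable subgroup of $G^m$ is closed.
\end{lemma}

\begin{proof}
Let $Z\sub G^k\times G$ be definable and Borel. By uniform finiteness, some finite $S\sub G$ meets every infinite fiber $Z_a$. The set of $a$ with $Z_a\cap S\ne\emptyset$ is Borel, and outside it the fibers are finite. By Lusin--Novikov, the projection of $Z$ is Borel. The first assertion follows by induction on formulas.

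Let $H\le G^m$ be definable of rank $r$. We may assume that it has degree $1$. Some coordinate projection $\pi$ maps $H$ onto $G^r$ with finite kernel, say of order $k$. The rule $\alpha(\pi(h))=kh$ defines a Borel, hence continuous, homomorphism $\alpha:G^r\to G^m$ with image $kH=H$. The map $\pi\circ\alpha$ is multiplication by $k$. This is an open surjection with finite kernel, so it is proper. Hence $\alpha$ is proper and $H$ is closed.
\end{proof}

By Kuratowski--Ulam and induction on $k$, a definable subset of $G^k$ of rank less than $k$ is meager.

\begin{definition}
A \emph{$\sigma$-set} is a definable set which is $F_\sigma$, or equivalently $\sigma$-compact. A \emph{$\sigma$-curve} is a plane curve which is a $\sigma$-set.
\end{definition}

The $\sigma$-sets include all open and all closed definable sets. They are preserved by finite unions, finite intersections, products, fibers and projections. So they are preserved by the quantifiers $\exists^{\ge k}$ and, by uniform finiteness, by $\exists^\infty$.

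We say that $Z\sub Y\times G^l$ \emph{splits} over an open $O\sub Y$ if, locally over $O$, it is a finite disjoint union of graphs of continuous functions. These functions are the \emph{branches} of $Z$.

\begin{lemma}\label{split}
\begin{enumerate}
\item Let $Y$ be locally compact and metrizable, and let $Z\sub Y\times G^l$ be $\sigma$-compact. Assume that $|Z_a|\le d$ for all $a$, with equality on a comeager set. Then $Z$ splits over a dense open subset of $Y$.
\item A $\sigma$-set in $G^k$ of rank less than $k$ is nowhere dense.
\item A $\sigma$-set $Z\sub G^k\times G^l$ whose fibers over tuples of rank $k$ are finite splits over a dense open subset of $G^k$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Write $Z$ as an increasing union of compact sets $Z^j$. Let $Y_j$ be the closed set of those $a$ for which $Z^j_a$ contains $d$ points at mutual distances at least $1/j$. By Baire's theorem, the interiors of the $Y_j$ have dense union. Over $Y_j$ the set $Z$ coincides with the compact set $Z^j$, so the $d$ points vary continuously.

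We prove (2) and (3) together by induction on $k$. Clause (2) is trivial for $k=0$, and for $k>0$ it follows from (3) for $k-1$. For (3), let $d$ be the size of the fibers over tuples of rank $k$. By (2), the $\sigma$-set $\{a:|Z_a|>d\}$ is nowhere dense. Apply (1) to the complement of its closure.
\end{proof}

\section{Plane curves}\label{s-curves}

\textbf{From now on $\CD$ is not locally modular.}

\begin{lemma}\label{nonaffine}
Some $\sigma$-curve is not affine.
\end{lemma}

\begin{proof}
Assume that all $\sigma$-curves are affine.

\smallskip\noindent\textbf{Claim.} \emph{Every strongly minimal subgroup $H\le G^2$ is definable over $\acl(\emptyset)$.}

We may assume that $H$ projects onto the first coordinate. If $G$ has non-trivial torsion, then it has infinite torsion, and so does $H$. Torsion points are algebraic, so the claim follows.

Suppose that $G$ is torsion-free and that the claim fails. Then $H$ is the graph of an endomorphism, and it belongs to an infinite definable family of endomorphisms. Non-zero definable endomorphisms are injective. Fix $a\neq0$. The values at $a$ of the members of the family form a cofinite set, so every $g\in G$ equals $(\alpha-\beta)(a)$ for two members $\alpha,\beta$. Set $g\cdot x=(\alpha-\beta)(x)$. This operation is well defined, definable and biadditive, and $a\cdot a=a$. It is Borel, so it is continuous in each variable, and hence jointly continuous by Baire's theorem.

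The graph of $x\mapsto x\cdot x$ is therefore a $\sigma$-curve. Being affine, it agrees outside a finite set with a map $x\mapsto\gamma(x)+b$, where $\gamma$ is an endomorphism. Then $k^2a=k\gamma(a)+b$ for almost all integers $k$. This is absurd, and the claim is proved.

\smallskip
Let $Z\sub G^m$ be a $\sigma$-set of rank $r>0$, and name its parameters. Take $z\in Z$ of rank $r$, say with $z_1,\dots,z_r$ independent. For $i\le r$ let $A_i=\acl(z_k:k\le r,\ k\ne i)$. Fix $j>r$. The pair $(z_i,z_j)$ lies on a $\sigma$-curve defined over $A_i$. So it lies on an $A_i$-definable coset of a strongly minimal subgroup $H_i$, which projects onto the first coordinate. Choose $u_i$ with $(z_i,u_i)\in H_i$. Then $z_j-u_i\in A_i$, and $u_i\in\acl(z_i)$ by the claim. Hence
\[
z_j-(u_1+\dots+u_r)\in A_1\cap\dots\cap A_r=\acl(\emptyset).
\]
As this holds for all $j>r$, the tuple $z$ lies in an $\acl(\emptyset)$-definable coset $S$ of a subgroup of rank $r$ and degree $1$.

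The coset $S$ is closed, by Lemma \ref{borel}. So if $Z$ is $\Delta^0_2$, then $Z\triangle S$ is $\Delta^0_2$ and has smaller rank or degree. By induction, every atomic relation is a boolean combination of cosets. This contradicts Fact \ref{HP}.
\end{proof}

\begin{proposition}
There is a $\sigma$-curve $C$ such that
\begin{equation}\label{sep}
C\cap(C+h)\text{ is finite for every non-zero }h\in G^2.
\end{equation}
\end{proposition}

\begin{proof}
Take a non-affine $\sigma$-curve and remove from it finitely many closed cosets. We obtain a $\sigma$-curve that meets every coset of a definable subgroup of rank $1$ in a finite set. Among such $\sigma$-curves, let $C_0$ have least degree. If $C_0\cap(C_0+h)$ is infinite, then by minimality it is cofinite in $C_0$. So the set of such $h$ is a definable subgroup $F$, and it is finite by the choice of $C_0$.

Let $k=|F|$ and $C=kC_0$. If $C\cap(C+h)$ is infinite, then $k(c-c')=h$ for infinitely many pairs $c,c'\in C_0$. Infinitely many of these pairs have the same difference $h'$. Then $h'\in F$, and $h=kh'=0$.
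\end{proof}

\textbf{We fix such a curve $C$ and name its parameters.} By \eqref{sep}, the map $(x,y)\mapsto ax+by$ is finite-to-one on $C$ for every non-zero $(a,b)\in\Z^2$.

\begin{proposition}
$G$ is a Lie group. Thus $G=\R^n/\Lambda$ for a discrete subgroup $\Lambda$, and $n\geq 1$.
\end{proposition}

\begin{proof}
Since $G$ is connected and non-trivial, $n\ge1$. Identify a neighborhood of $0$ with $B\times P$, where $B$ is an open ball in $\R^n$ and $P$ is profinite. Let $p\in P$. By Lemma \ref{split}(1), $C$ contains the graph $\Gamma_p$ of a continuous function on a small ball in $B\times\{p\}$.

If this ball is small enough, then $\Gamma_p-\Gamma_p\sub(B\times P)^2$. As this set is connected and contains $0$, it lies in $(B\times\{0\})^2$. By \eqref{sep}, subtraction is finite-to-one on $\Gamma_p\times\Gamma_p$ off the diagonal. So $\Gamma_p-\Gamma_p$ has non-empty interior in $B^2$, by Fact \ref{top}(1).

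If $P$ were infinite, it would be uncountable, and some $h\ne0$ would belong to infinitely many of the sets $\Gamma_p-\Gamma_p$. The $\Gamma_p$ are pairwise disjoint, so this would contradict \eqref{sep}.
\end{proof}

\section{Frontiers of plane curves}\label{s-frontier}

\subsection{Generic points}

Expand $\CD$ by a sort for a countable basis of the topology, with the membership relation and with every basic open set named. In this expansion, closures of definable sets are definable. For countable $A\sub G$, call $a\in G^k$ \emph{generic over $A$} if $\rk(a/A)=k$ and $a$ lies in no nowhere dense set that is $A$-definable in the expansion.

The generic points form a comeager set. An $A$-definable set $Z$ as in Lemma \ref{split}(3) splits near each of them.

\begin{lemma}\label{chart}
Let $Z\sub G^m$ be an $A$-definable $\sigma$-set and $z\in Z$. Let $\pi,\rho:Z\to G^k$ be coordinate projections whose fibers through $z$ are finite. If $\pi(z)$ is generic over $A$, then so is $\rho(z)$, and both maps are local homeomorphisms at $z$.
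\end{lemma}

\begin{proof}
Clearly $\rk(\rho(z)/A)=k$. Let $Z'$ be the $\sigma$-set of points of $Z$ lying in an infinite fiber of $\rho$. With respect to $\pi$, both $Z$ and $Z'$ split over an open set $O\ni\pi(z)$ that is $A$-definable in the expansion. Hence so does $Z\sm Z'$. Along each branch of $Z\sm Z'$, the map $\rho$ is continuous and finite-to-one.

Let $N\sub G^k$ be closed, nowhere dense and $A$-definable in the expansion. By Fact \ref{top}(1), the set $O\cap\pi(\rho^{-1}(N)\sm Z')$ is nowhere dense, so it omits $\pi(z)$. Thus $\rho(z)\notin N$, and $\rho(z)$ is generic. The last assertion follows from Lemma \ref{split}(3).
\end{proof}

\subsection{Finiteness of the frontier}

\begin{theorem}\label{frontier}
For every $\sigma$-curve $X$, the frontier $\overline X\sm X$ is finite.
\end{theorem}

\begin{proof}
After removing finitely many horizontal and vertical lines, we may assume that both projections of $X$ are finite-to-one. Name the parameters of $X$. For $x=(x_1,x_2)\in G^2$ and $c=(c_1,c_2)\in C\times C$, let
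\[
\Sigma(x,c)=\{(y,v)\in X\times G:\ c_i+(y_i-x_i,v)\in C\text{ for }i=1,2\}.
\]
Note that $(x,0)\in\Sigma(x,c)$ whenever $x\in X$. We write $c_i=(s_i,u_i)$ and $s=(s_1,s_2)$.

\smallskip\noindent\textbf{Claim 1.} \emph{There are $N\in\N$ and a finite $F\sub G^2$ such that $|\Sigma(x,c)|=N$ whenever $x\notin F$ and $\rk(c/x)=2$.}

Put $a=s-x$ and $b=u_2-u_1$. The substitution $w=u_1+v$ identifies $\Sigma(x,c)$ with
\[
\{(y,w)\in X\times G:\ (y_1+a_1,w)\in C,\ (y_2+a_2,w+b)\in C\}.
\]
The set of all $(a,b,y,w)$ satisfying these conditions has rank $3$. So for $(a,b)$ of rank $3$, the number of solutions is a fixed finite $N$.

Suppose that $x_i\notin\acl(\emptyset)$ for some $i$, and that $\rk(c/x)=2$. We show that $\rk(a,b)=3$. We have $\rk(a/x)=2$. Assume that $b\in\acl(a)$, and let $(x',c')$ be an independent copy of $(x,c)$ over $\acl(a)$. Then $\rk(a/xx')=2$, and
\[
u_1-u_1'=u_2-u_2'\in\acl(xx'a_1)\cap\acl(xx'a_2)=\acl(xx').
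\]
Thus $c_i-c_i'=(x_i-x_i',u_i-u_i')$ is non-zero and algebraic over $xx'$. By \eqref{sep}, $c_i$ is algebraic over $xx'$. Hence so is $a_i$, a contradiction.

The set $F$ of those $x$ for which the asserted count fails is definable, by definability of rank. We have shown that all its elements are algebraic. By saturation it is finite, which proves Claim 1.

\smallskip
Suppose now that $x\in\overline X\sm(X\cup F)$. Choose $c\in C\times C$ with $s$ generic over $x$. Near $c_i$, the curve $C$ is the graph of a continuous function. So every $s'$ near $s$ determines a unique $c(s')\in C\times C$ near $c$.

\smallskip\noindent\textbf{Claim 2.} \emph{Let $(y,v)\in\Sigma(x,c)$, and let $U$ be a neighborhood of $(y,v)$. Then $\Sigma(x',c(s'))$ meets $U$ for all $(x',s')$ close enough to $(x,s)$.}

Let $h_i=(y_i-x_i,v)$. Since $y\ne x$, at least one $h_i$ is non-zero. If $h_i\neq0$, then $c_i\in\acl(h_i)$ by \eqref{sep}. If the other one were zero, then $v=0$ and $y\in\acl(x)$, so $c_i\in\acl(x)$, which is false. Hence both are non-zero, $c\in\acl(x,y,v)$, and $\rk(y,v/x)=2$.

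Consider the $x$-definable $\sigma$-set
\[
Z=\{(c',y',v'):c'\in C\times C,\ (y',v')\in\Sigma(x,c')\}.
\]
Its fiber over $s$ is finite, by Claim 1. Its fiber over $(y_i,v)$ is finite for $i=1,2$, by \eqref{sep} and because $v\ne0$. By Lemma \ref{chart}, each $(y_i,v)$ is generic over $x$, and therefore so is each $h_i$. Moreover, the projection of $Z$ to the coordinates $s$ is injective near $(c,y,v)$.

By genericity, $X$ has a branch $\eta$ with $\eta(y_1)=y_2$. Likewise there are continuous maps $\gamma_i$, defined near $h_i$, such that $\gamma_i(h_i)=c_i$ and both $\gamma_i(h)$ and $\gamma_i(h)+h$ lie in $C$. For $x'$ near $x$ and $(t,v')$ in a small closed ball around $(y_1,v)$, let $\psi_{x'}(t,v')\in G^2$ consist of the first coordinates of
\[
\gamma_1(t-x_1',v')\quad\text{and}\quad\gamma_2(\eta(t)-x_2',v').
\]
The map $\psi_x$ is injective and sends $(y_1,v)$ to $s$. Also, $\psi_{x'}\to\psi_x$ uniformly as $x'\to x$. By Fact \ref{top}(2), the equation $\psi_{x'}(t,v')=s'$ has a solution in the ball whenever $(x',s')$ is close to $(x,s)$. Then $((t,\eta(t)),v')\in\Sigma(x',c(s'))$, which proves Claim 2.

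\smallskip
Choose pairwise disjoint neighborhoods of $(x,0)$ and of the $N$ points of $\Sigma(x,c)$. Take $x'\in X\sm F$ close to $x$, and $s'$ close to $s$ and generic over $x'$. By Claim 2, $\Sigma(x',c(s'))$ contains $N$ points other than $(x',0)$. It also contains $(x',0)$. This contradicts Claim 1.
\end{proof}

Call a plane curve \emph{regular} if it is closed and both its projections are finite-to-one. By the theorem, every $\sigma$-curve is, up to a finite set, a finite union of regular curves, horizontal lines and vertical lines. We replace $C$ by its closure, so that $C$ is regular.

\begin{corollary}\label{inj}
On a regular curve $X$, each projection is locally injective outside a finite set.
\end{corollary}

\begin{proof}
Suppose that the second projection is not locally injective at $(x,y)$. Then $(x,x)$ is in the frontier of
\[
\{(x',x''):x'\ne x''\text{ and }(x',y'),(x'',y')\in X\text{ for some }y'\}.
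\]
This is a $\sigma$-set of rank at most $1$, so its frontier is finite. The other projection is treated in the same way.
\end{proof}

\section{The space of Jacobian matrices}\label{s-jac}

\textbf{In this section $n\ge2$.} A \emph{$\sigma$-function} is a continuous map from a small open ball in $\R^n$ to $\R^n$ whose graph, taken modulo $\Lambda$, is contained in a $\sigma$-curve. Translates and $\Q$-linear combinations of $\sigma$-functions are $\sigma$-functions.

\begin{lemma}\label{identity}
A non-constant $\sigma$-function is finite-to-one, and is locally injective outside a finite set.
\end{lemma}

\begin{proof}
Up to finitely many points, its graph is covered by a regular curve and finitely many horizontal lines. These sets are closed and have finite pairwise intersections. A ball minus a finite set is connected, so one of them contains the whole graph. Now apply Corollary \ref{inj}.
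\end{proof}

Translating a branch of $C$, we obtain a $\sigma$-function $f$ defined near $0$. For small $a\in\R^n$, let
\[
f_a(x)=f(x+a)-f(x).
\]
By \eqref{sep}, $f_a-f_{a'}$ is non-constant on every ball when $a\ne a'$. In particular, $f_a$ is non-constant for $a\neq 0$.

The next proof follows the idea of \cite{Ca2}, where ramification is produced by intersecting a curve with its negative.

\begin{proposition}
$n=2$.
\end{proposition}

\begin{proof}
Assume $n\ge3$. We first show that a non-constant $\sigma$-function $g$ is locally injective at every point $p$. Choose a closed ball $B$ around $p$ such that on $B\sm\{p\}$ the map $g$ is locally injective and omits $g(p)$. Let $B'$ be an open ball around $g(p)$ disjoint from $g(\partial B)$. Let $U$ be the component of $B\cap g^{-1}(B')$ containing $p$.

Then $g:U\sm\{p\}\to B'\sm\{g(p)\}$ is a proper local homeomorphism, so it is a covering. Its domain is connected and its target is simply connected. Hence it is injective.

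The $\sigma$-function $x\mapsto f(a+x)+f(a-x)$ is even, so it is not locally injective at $0$. It is therefore constant, for every $a$. Thus $f$ preserves midpoints and is affine. But then $f_a$ is constant, a contradiction.
\end{proof}

By Lemma \ref{identity}, a non-constant $\sigma$-function has the same local degree $\pm1$ at all but finitely many points. Call this its \emph{sign}. Fact \ref{top}(2) gives the following.

\begin{quote}
$(*)$ Let $u$ be continuous and injective on a closed disc. Then every $\sigma$-function uniformly close to $u$ on that disc is non-constant, and its sign is the degree of $u$.
\end{quote}

\begin{lemma}\label{positive}
Every non-constant $\sigma$-function $g$ has sign $+1$.
\end{lemma}

\begin{proof}
We may assume that $g$ is defined near $0$. Let $a$ range over a small disc centered at $0$, and let $k\geq 1$. The function $g/k+f_a$ is constant for at most one $a$. By $(*)$ and connectedness, its sign is the same for all other $a$. Taking $a=0$, we see that this is the sign of $g$.

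Now fix $a\ne0$ and let $k\to\infty$. By $(*)$, the functions $g$ and $f_a$ have the same sign. This applies also to the identity function in place of $g$, so the sign is $+1$.
\end{proof}

\begin{theorem}\label{holo}
There is a linear identification of $\R^2$ with $\C$ under which all $\sigma$-functions are holomorphic.
\end{theorem}

\begin{proof}
Consider the smooth maps which, near $0$, are uniform limits of $\sigma$-functions. Let $\mathfrak L$ be the set of their Jacobian matrices at $0$. This is a real linear subspace of $M_2(\R)$ containing $I$. By $(*)$ and Lemma \ref{positive}, $\det\geq0$ on $\mathfrak L$.

On the matrices of trace zero, $\det$ is a quadratic form of signature $(1,2)$. So a subspace on which it is non-negative has dimension at most $1$. Therefore $\mathfrak L=\R I+\R J$, where $J^2=-I$ or $J^2=0$.

The convolution of a $\sigma$-function $g$ with a smooth kernel of small support is a uniform limit of $\Q$-linear combinations of translates of $g$. Hence all its Jacobian matrices lie in $\mathfrak L$. Suitable convolutions converge to $g$ locally uniformly.

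Suppose that $J^2=0$. Choose coordinates in which $\mathfrak L$ is lower triangular. Then the first coordinate of $f(x_1,x_2)$ does not depend on $x_2$. For $a=(0,t)$, the function $f_a$ then takes values in a line, contradicting Lemma \ref{identity}.

So $J^2=-I$. The convolutions are holomorphic for the complex structure $J$, and hence so are their limits.
\end{proof}

Thus, when $n\geq 2$, the group $G=\C/\Lambda$ is $\C$, $\C^\times$ or an elliptic curve. We let $\widehat G$ be its smooth projective completion.

\section{Poles of plane curves}\label{s-poles}

We now know that $n\in\{1,2\}$.

\subsection{Finiteness of the set of poles}

\begin{theorem}\label{poles}
A regular curve $X$ splits over a cofinite subset of $G$.
\end{theorem}

\begin{proof}
Choose a finite $F\sub G$ such that, over $G\sm F$, the first projection of $X$ is locally injective and all its fibers have the same size $d$. For compact $L\sub G$, let
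\[
T_L=\{x\in G\sm F:X_x\sub L\}.
\]
Suppose that points $x_k\in T_L$ converge to $x\notin F$. Along a subsequence, the $d$ points of $X_{x_k}$ converge to points of $X_x\cap L$. The limits are distinct by local injectivity, so they exhaust $X_x$. Hence $T_L$ is closed in $G\sm F$, and $X$ splits over its interior.

Call $x\in G\sm F$ a \emph{pole} if it is interior to no $T_L$. The set $E$ of poles is closed in $G\sm F$, and is nowhere dense by Baire's theorem. We must show that it is finite. We may assume that $G$ is not compact, so $G$ is $\R$, $\C$ or $\C^\times$.

For $n=2$, call a pole \emph{accessible} if it is isolated in $E$. Over a punctured disc around such a pole, $X$ is a finite union of punctured discs. On each of them the second coordinate is holomorphic and has fibers of bounded size, so it extends to a holomorphic map into $\widehat G$. One of these extensions takes a value outside $G$ at the center. For $n=1$, call a pole \emph{accessible} if it is an endpoint of an interval in $G\sm(E\cup F)$ over which some branch is unbounded near that endpoint.

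In both cases, the second coordinates of the points of $X$ over any neighborhood of an accessible pole fill a neighborhood of an end of $G$. There are at most two ends, and the fibers of the second projection have bounded size. So there are only finitely many accessible poles. Add them to $F$.

Suppose that $E$ is still non-empty. By Baire's theorem in $E$, there are a compact $L$ and a ball $U\sub G\sm F$, centered at a pole, such that $E\cap U\sub T_L$. Let $L'$ be a large closed interval, disc or annulus containing $L$ in its interior. Since $X$ is closed, we can shrink $U$ so that $X$ misses $U\times\partial L'$.

Call the points of $X_x\sm L'$ \emph{large}. Their number is locally constant on $U\sm E$. As $x$ approaches a point of $E\cap U$, they leave every compact set. We claim that there are no large points over $U\sm E$.

If $n=1$, a large point would produce an accessible pole. If $n=2$, put $\zeta(y)=1/y$ on the part of $G\sm L'$ near $\infty$, and $\zeta(y)=y$ on the part near $0$, if there is one. For $x\in U$, let $u(x)$ be the product of the $\zeta(y)$ over the large $y\in X_x$. Let $u(x)=0$ if there are no such $y$. Then $u$ is continuous on $U$, holomorphic on $U\sm E$, and zero on $E\cap U$. By Rad\'o's theorem \cite[Theorem 12.14]{Ru}, a continuous function that is holomorphic off its zero set is holomorphic. The center of $U$ is a non-isolated zero of $u$, so $u=0$. The claim follows.

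Since $T_{L'}$ is closed and $E$ is nowhere dense, we get $U\sub T_{L'}$. Then the center of $U$ is not a pole, a contradiction.
\end{proof}

\begin{corollary}\label{algebraic}
If $n=2$, then every $\sigma$-curve is constructible.
\end{corollary}

\begin{proof}
It suffices to treat a regular curve. Up to a finite set, it is a finite holomorphic covering of a cofinite subset of $\widehat G$. So it is obtained from finitely many compact Riemann surfaces by removing finitely many points. The second coordinate has fibers of bounded size, so it has no essential singularities. Thus both coordinates extend to holomorphic maps into $\widehat G$, and the curve is algebraic.
\end{proof}

\subsection{Dimension one}

\begin{proposition}
$n\ne1$.
\end{proposition}

\begin{proof}
Assume $n=1$. By Theorem \ref{poles}, $C$ is the union of a finite set and finitely many \emph{arcs}, each the graph of a branch over an open interval. Let $(a,b)\in\Z^2$ be non-zero. Then $ax+by$ is strictly monotone along each arc, after subdivision into finitely many pieces. For $b\neq0$, this follows by applying Corollary \ref{inj} to the closure of $\{(x,ax+by):(x,y)\in C\}$.

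\smallskip\noindent\textbf{Case 1.} $G=\R/\Z$.

Lift the arcs to $\R^2$. For a real linear form $v$, let $\|v\|$ be the sum of the total variations of $v$ along the lifts. If $v$ is integral and non-zero, then $\|v\|$ is the size of almost all fibers of $v:C\to G$. So $\|\cdot\|$ is a seminorm with integer values on $\Z^2$. By a theorem of Thurston \cite{Th}, such a seminorm is the maximum of finitely many integral linear functions.

The plane of forms is therefore a finite union of cones, each spanned by independent integral forms $v,w$ with $\|v+w\|=\|v\|+\|w\|$. Choose a subarc on which all these finitely many generators are strictly monotone. The equality forces $v$ and $w$ to increase in the same direction along it. Then every non-zero real form is strictly monotone on this subarc. This is false for a form that vanishes on one of its chords.

\smallskip\noindent\textbf{Case 2.} $G=\R$.

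At each of its two extremities, an arc either converges to a point of $C$ or goes to infinity. Call the extremities of the second kind \emph{ends}. Along a given end, $y-\lambda x$ has a finite limit for at most one $\lambda\in\Q$. Call $\lambda\in\Q$ \emph{good} if this happens for no end.

For good $\lambda$, the map $y-\lambda x$ is proper on $C$. The size of almost all of its fibers equals the number of ends along which it tends to $+\infty$. It also equals the number along which it tends to $-\infty$. So this size is half the number of ends. Call it $N$; it does not depend on $\lambda$.

Let $\ell$ be a line of good slope, meeting $C$ in $p_1,\dots,p_k$ from left to right. Near $p_i$, the set $C\sm\{p_i\}$ consists of $a_i$ half-arcs above $\ell$ and $b_i$ half-arcs below it. Moving $\ell$ slightly up and down shows that $\sum a_i=\sum b_i=N$.

For $1\le j<k$, choose a line close to $\ell$, of good slope and meeting $C$ in exactly $N$ points, that passes above $p_1,\dots,p_j$ and below $p_{j+1},\dots,p_k$. By the intermediate value theorem,
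\[
\sum_{i\le j}a_i+\sum_{i>j}b_i\le N,\qquad\text{that is,}\qquad\sum_{i\le j}a_i\le\sum_{i\le j}b_i.
\]
The opposite tilt gives the reverse inequality. Hence $a_i=b_i$ for all $i$.

By \eqref{sep}, an arc of $C$ is not straight. So the slopes of its chords fill an interval, and some chord has a good slope $\lambda$. Then $y-\lambda x$ has a strict local extremum at an interior point of the arc. For the line of slope $\lambda$ through that point, $\{a_i,b_i\}=\{0,2\}$ there. This is a contradiction.
\end{proof}

\section{The main theorem}\label{s-main}

We have identified $G$ with a one-dimensional complex algebraic group in such a way that all $\sigma$-curves are constructible.

\begin{lemma}\label{full}
A non-locally modular expansion of $\la G;+\ra$ by constructible sets defines all constructible sets.
\end{lemma}

\begin{proof}
Apply Fact \ref{EHP} in the real field. The resulting field $K$, and the isomorphism of $G$ with a $K$-algebraic group, are definable in $\C$. By \cite[Theorem 4.15]{Po}, $K$ is definably isomorphic to $\C$. So the $K$-constructible sets correspond to the $\C$-constructible ones.
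\end{proof}

By Fact \ref{HP}, this applies to $\la G;+,C\ra$. Hence all constructible sets are definable in $\CD$.

\begin{lemma}\label{higher}
\begin{enumerate}
\item A $\sigma$-set $Z\sub G^m$ of rank $r$ is contained in an algebraic set of dimension $r$.
\item An irreducible subvariety $X\sub G^m$ of dimension $r\geq 1$ does not contain two disjoint $\sigma$-sets of rank $r$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Choose a coordinate projection of $Z$ to $G^r$ whose image has rank $r$. By Lemma \ref{split}, over some box $Z$ is a finite union of continuous graphs. Consider a coordinate of one of the branches, and fix all variables but one. The graph of the resulting function lies in a $\sigma$-curve, so the function is holomorphic and algebraic.

A continuous, separately holomorphic function is holomorphic. A holomorphic function that is algebraic in each variable separately is algebraic \cite[Chapter IX]{BM}. So the graphs lie in an algebraic set $X$ of dimension $r$. The $\sigma$-set $Z\sm X$ has empty fibers over the box, so it has smaller rank or degree than $Z$. We conclude by induction.

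(2) Suppose that $Z_1,Z_2$ are two such sets. By Lemma \ref{split}, each contains a manifold of real dimension $2r$, and so has non-empty interior in $X$. Any two points of $X$ lie on an irreducible algebraic curve in $X$ \cite[\S6]{Mu}. So there is such a curve $Y$ that meets both $Z_1$ and $Z_2$ in infinite sets.

Let $\pi$ be a coordinate that is non-constant on $Y$. Choose a rational function $\theta$ on $Y$ such that $(\pi,\theta)$ is injective outside a finite set. We may take $\theta$ non-constant. Let $\wp$ be a non-constant rational function on $G$. Then
\[
\{(\pi(p),g):p\in Z_1\cap Y,\ \wp(g)=\theta(p)\}
\]
is a $\sigma$-curve, so it is constructible. It determines $Z_1\cap Y$ up to a finite set. Hence $Z_1\cap Y$ is constructible, and so cofinite in $Y$. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
We show by induction on the rank $r$ that every definable $\Delta^0_2$ set $Z$ is constructible. This is clear for $r=0$. In general, Lemma \ref{higher}(1) covers $Z$ by finitely many irreducible varieties $X$ of dimension at most $r$. For each of them, $X\cap Z$ and $X\sm Z$ are $\Delta^0_2$. By Lemma \ref{higher}(2), one of the two has rank less than $r$, and is constructible by induction. So $Z$ is constructible.

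Thus the atomic relations are constructible, and hence so are all definable sets. We have already proved the converse. Bi-interpretability with $\C$ follows as in \cite{EHP}.

Finally, suppose that the language is uncountable. Let $\CD_0$ be a non-locally modular reduct to a countable language containing $+$. Let $S$ be any atomic relation of $\CD$. Applying the countable case and Lemma \ref{full} to $\la\CD_0,S\ra$, we see that $S$ is definable in $\CD_0$. So $\CD$ and $\CD_0$ have the same definable sets.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cont}]
Suppose first that the structure is locally modular. By Fact \ref{HP}, the graph of $f$ agrees up to a finite set with a coset of a strongly minimal subgroup. This subgroup is divisible, and it is closed by Lemma \ref{borel}. So it is a real subspace, and $f$ is affine. Otherwise Theorem \ref{main} applies, and a continuous constructible function $\C\to\C$ is a polynomial.
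\end{proof}

\section{A counterexample of class $G_\delta$}\label{s-counter}

We first describe a strongly minimal theory $T$ of vector spaces with a plane curve. It is a variant of Hrushovski's constructions \cite{Hr1,Hr2}, and the arguments of Section \ref{s-theory} follow his. We then realize $T$ on $\la\R^n;+\ra$ by a $G_\delta$ set.

\subsection{A strongly minimal theory}\label{s-theory}

Consider structures $(M,C)$, where $M$ is a $\Q$-vector space and $C\sub M^2$. The elements of $C$ are called \emph{points}. A point is \emph{in} a subspace $A$ if it belongs to $A^2$. For a tuple $p$ from $M^2$, we let $\dim(p/A)$ be the linear dimension of its coordinates over $A$.

A subspace $A$ is \emph{strong} if any $r$ distinct points outside $A$ have dimension at least $r$ over $A$. Strongness is transitive, and is preserved by finite intersections and directed unions. If $B$ is finite-dimensional over $A$, put
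\[
\delta(B/A)=\dim(B/A)-|C\cap(B^2\sm A^2)|.
\]
If $A$ is strong, then such a $B$ lies in a strong subspace that is finite-dimensional over $A$. To find one, minimize $\delta$.

For a subspace $W\sub(\Q^2)^m$ and $J\sub\{1,\dots,m\}$, let $W^J$ be the projection of $W$ to the entries in $J$. Let $W_J$ be the space of vectors of $W$ supported on $J$.

\begin{definition}
A \emph{pattern} of size $m\geq 1$ is an $m$-dimensional subspace $W\sub(\Q^2)^m$ such that $\dim W^J>|J|$ for every non-empty proper $J$. Equivalently, $\dim W_J<|J|$ for every such $J$. For each pattern, fix a linear map $L_W:(\Q^2)^m\to\Q^m$ with kernel $W$.

A \emph{flat} $\Phi$ of pattern $W$ is an equation $L_W(p)=e$, where $p\in(M^2)^m$ and $e\in M^m$. We exclude the equation $p_1=p_2$ of size $2$. We write $\la\Phi\ra$ for the span of $e$. A \emph{solution} of $\Phi$ is a tuple of distinct points satisfying it. Two solutions are \emph{disjoint} if they have no point in common.
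\end{definition}

\begin{lemma}\label{allnone}
Let $W$ be a pattern of size $m$, let $L_W(p)\in A^m$, and let $J=\{j:p_j\notin A^2\}$. Then $\dim(p/A)\le\dim W_J$.

Suppose also that $A$ is strong and that the $p_j$, $j\in J$, are distinct points. Then either $J=\emptyset$, or $|J|=m=\dim(p/A)$.
\end{lemma}

\begin{proof}
Modulo $A$, the tuple $p$ lies in $W_J\otimes(M/A)$. Under the extra assumptions, this gives $|J|\le\dim(p/A)\le\dim W_J$.
\end{proof}

In the last case of the lemma, we call $p$ \emph{free over $A$}. Let $M[\Phi]$ be obtained from $M$ by adjoining a tuple $p$ that satisfies $\Phi$ and has dimension $m$ over $M$, and adding its entries to $C$. These entries are distinct: if $p_j-p_k$ vanishes on $W$, then $\dim W^{\{j,k\}}\le2$, so $m=2$ and $W$ is the diagonal, and in that case $e\neq0$. Also, $M$ is strong in $M[\Phi]$.

Fix a finite-to-one function $\mu$ from patterns to $\N$, invariant under rearranging the entries, such that $\mu(W)\ge m^2$ when $W$ has size $m$. An \emph{overflow} is a family of $\mu(W)+1$ pairwise disjoint solutions of a single flat of pattern $W$. Let $\CK$ be the class of structures in which $0$ is strong and there is no overflow.

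Let $T$ say that $M\ne0$, that $M\in\CK$, and that $M[\Phi]$ has an overflow for every flat $\Phi$.

\begin{lemma}\label{embed}
$T$ is a first-order theory. Let $M\models T$, let $A\sub M$ be strong, and let $\Phi$ be a flat over $A$ with $A[\Phi]\in\CK$. Then $\Phi$ has a solution in $M$ that is free over $A$.
\end{lemma}

\begin{proof}
Membership in $\CK$ is expressed by universal axioms. Let $M\in\CK$, and let $\Phi$ have pattern $W$ and size $m$. Consider an overflow in $M[\Phi]$, for a flat $\Psi$ of pattern $W'$ and size $m'$. There are two cases.

(a) One of its solutions lies in $M$. Then $\Psi$ is a flat over $M$. Another solution contains a new point, so it is free over $M$ by Lemma \ref{allnone}. By the definition of a pattern, it consists of all the new points. Hence $\Psi$ is a rearrangement of $\Phi$, and $\Phi$ has $\mu(W)$ disjoint solutions in $M$.

(b) Each of its solutions contains a new point. Then $\mu(W')<m$.

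So for a given $W$, only finitely many $W'$ can occur. For each of them, and each placement of the new points, the existence of an overflow is an existential condition on the parameter of $\Phi$. Thus $T$ is first-order.

Now let $M\models T$, and let $B=A[\Phi]\sub M[\Phi]$. In case (a), the $\mu(W)$ solutions do not all lie in $A$, because $B\in\CK$. By Lemma \ref{allnone}, one of them is free over $A$.

We show that case (b) is impossible. The subspace $B$ is strong in $M[\Phi]$. If one solution of the overflow lay in $B$, then by Lemma \ref{allnone} all of them would, contradicting $B\in\CK$. So the entries of the $i$th solution that lie outside $B$ form a non-empty proper set $J_i$. Over $B+\la\Psi\ra$, this solution has dimension at most $|J_i|-1$. Since $B$ is strong,
\[
\sum_i|J_i|\le m'+\sum_i(|J_i|-1).
\]
This gives $\mu(W')+1\le m'$, a contradiction.
\end{proof}

\begin{proposition}\label{theory}
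Every model of $T$ is strongly minimal, is not locally modular, and interprets no infinite field.
\end{proposition}

\begin{proof}
We work in sufficiently saturated and homogeneous models.

\smallskip\noindent\emph{Strong minimality.} Let $A\subsetneq B$ be countable strong subspaces, with $B$ finite-dimensional over $A$ and with no strong subspace strictly between them. Then one of the following holds:
\begin{enumerate}
\item[(i)] $B\cong A[\Phi]$ over $A$, for some flat $\Phi$;
\item[(ii)] $B=A+\Q b$, and $B$ has no points outside $A$.
\end{enumerate}
Indeed, suppose that some $r\ge1$ points of $B$ outside $A$ have dimension exactly $r$ over $A$. A minimal such set generates a strong subspace as in (i). If there is no such set, then $A+\Q b$ is strong and as in (ii), for any $b\in B\sm A$.

Extensions of type (i) are algebraic. To see this, apply Lemma \ref{allnone} over the strong subspace generated by $A$ and one free solution. It shows that any other free solution is disjoint from the first or is a rearrangement of it. So there are finitely many free solutions.

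Consequently, if $b\notin\acl(A)$, then $b$ lies in no $B$ with $\delta(B/A)=0$. So $A+\Q b$ is strong and of type (ii). Together with Lemma \ref{embed}, this shows that the isomorphisms between countable strong subspaces have the back-and-forth property. In particular, all elements outside $\acl(A)$ have the same type over $A$. Hence $T$ is strongly minimal. Since extensions of type (ii) realize this type, we also obtain:
\begin{equation}\label{rank}
\rk(B/A)\le\delta(B/A),\quad\text{with equality if and only if $B$ is strong}.
\end{equation}
Here $A$ is countable and strong, and $B$ is any finite-dimensional extension of $A$.

\smallskip\noindent\emph{Failure of local modularity.} For $m=1$, case (b) of Lemma \ref{embed} cannot occur. So every vertical line meets $C$ in a non-empty finite set. Thus $C$ is a plane curve, and $\acl(\emptyset)$ is infinite. The flats $p_1-p_2=h$ show that $C$ satisfies \eqref{sep}. Now apply Fact \ref{HP}.

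\smallskip\noindent\emph{Absence of fields.} The least strong subspace containing a finite-dimensional extension $B$ of a strong $A$ is spanned over $B$ by finitely many points. These points are permuted by the automorphisms over $B$, so they are algebraic over $B$. Hence every algebraically closed set containing $A$ is a directed union of strong subspaces finite-dimensional over $A$. In particular, it is strong.

Let $B_1,B_2$ be countable and algebraically closed, and let $E=B_1\cap B_2$. For strong $B_i'\sub B_i$ finite-dimensional over $E$, we have by \eqref{rank}
\[
\rk(B_1'B_2'/E)\le\delta(B_1'+B_2'/E)\le\rk(B_1'/E)+\rk(B_2'/E).
\]
Examining equality, we see that $B_1$ and $B_2$ are independent over $E$ if and only if $B_1+B_2$ is strong and each of its points is in $B_1$ or in $B_2$.

We now verify CM-triviality, in the form given in \cite{Hr1}. By weak elimination of imaginaries, it is enough to use real elements. Let $A,B_1,B_2,E$ be countable and algebraically closed, and write $\bar B_i=\acl(EB_i)$ and $F=\acl(B_1B_2)$. Assume that $B_1,B_2$ are independent over $E$, that $F\cap\bar B_i=B_i$, and that $B_i\cap E=A$. We must show that $B_1,B_2$ are independent over $A$.

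We have $B_1\cap B_2=A$. The subspace $F\cap(\bar B_1+\bar B_2)$ is strong, and each of its points is in $B_1$ or in $B_2$. So the same holds for its subspace $B_1+B_2$, as required. Finally, a CM-trivial stable theory interprets no infinite field \cite{Pi2}.
\end{proof}

\subsection{A supply of solutions}

Let $V=\R^n$. We first prepare, continuously, many candidate solutions for every flat. The Baire category argument is modeled on Mycielski's construction of independent perfect sets \cite{My}.

For each pattern, cover the parameters $e$ of its flats by countably many compact sets. List the resulting pairs as $(W_\alpha,Q_\alpha)$, $\alpha\in\N$, each one infinitely often. Let $X_\alpha$ be pairwise disjoint copies of $2^\N\times2^\N$. Let $\pi:X_\alpha\to Q_\alpha$ be a continuous surjection that factors through the first coordinate. Then
\begin{equation}\label{lift}
\text{every Borel subset of $Q_\alpha$ is the bijective image of a $G_\delta$ subset of $X_\alpha$}.
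\end{equation}
Indeed, $2^\N\to Q_\alpha$ has a Borel section. A Borel subset of $2^\N$ is the injective projection of a closed subset of $2^\N\times\N^\N$ \cite[\S13]{Ke}, and $\N^\N$ embeds in $2^\N$ as a $G_\delta$ set.

For $x\in X_\alpha$, call $\alpha$ the \emph{level} of $x$ and write $W(x)=W_\alpha$. Let $\Phi_x$ be the flat $L_{W(x)}(p)=\pi(x)$.

\begin{lemma}\label{kappa}
There is a continuous map $\kappa$ on $\bigsqcup X_\alpha$ with the following properties.
\begin{enumerate}
\item $\kappa(x)$ satisfies the equation $\Phi_x$, and each of its entries has norm greater than the level of $x$.
\item Let $x_1,\dots,x_r$ be distinct, $r\geq 1$. Let $\lambda_i$ be rational linear forms such that $\lambda_i$ does not vanish on $W(x_i)$. Then $\sum_i\lambda_i(\kappa(x_i))\ne0$.
\end{enumerate}
\end{lemma}

\begin{proof}
For each $\alpha$, the continuous maps on $X_\alpha$ satisfying (1) form an open subset of a closed affine subspace of a separable Banach space. This set is non-empty, because $W_\alpha$ contains a vector with no zero entry. The product of these sets is a Polish space.

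Fix pairwise disjoint clopen sets $U_1,\dots,U_r$, each contained in one level, and fix forms $\lambda_i$ as in (2). There are countably many such choices. The set of $\kappa$ satisfying (2) throughout $U_1\times\dots\times U_r$ is open, by compactness. It suffices to show that it is dense.

Approximate $\lambda_i\circ\kappa$ on $U_i$ by a locally constant function $g_i:U_i\to V$. By adding a small constant to $g_1$, arrange that $\sum g_i(x_i)$ never vanishes. Choose $w_i$ in the pattern of $U_i$ with $\lambda_i(w_i)=1$. On $U_i$, add $w_i\otimes(g_i-\lambda_i\circ\kappa)$ to $\kappa$. This small change preserves (1), and replaces $\lambda_i\circ\kappa$ by $g_i$.
\end{proof}

Fix such a $\kappa$. We call $x$ a \emph{block}, and we call the entries of $\kappa(x)$ its points. Let $P\sub V^2$ be the set of points of all blocks.

The points of one block are distinct, by (2) and the exclusion of the equation $p_1=p_2$. Different blocks have no common point: apply (2) to a form on $\Q^2$ that vanishes on neither of the two relevant spaces $W(x)^{\{j\}}$. Moreover, $0$ is strong in $(V,P)$. Indeed, from any set $J$ of points of a block $x$ we can make $|J|$ linear forms that are independent on $W(x)$. By (2), the values of all these forms, over distinct blocks, are linearly independent.

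A solution in $(V,P)$ of a flat $\Psi$ is \emph{planned} if, after a rearrangement of the entries, it is some $\kappa(x)$ and $\Psi$ is $\Phi_x$. Otherwise it is \emph{accidental}.

Let $q$ be a solution of a flat of pattern $W$, and let $x$ be a block. We define a linear map $L_{q,x}$ on tuples of the same length as $\kappa(x)$. Put the entries of such a tuple in the positions that the corresponding points of $x$ occupy in $q$. Fill the other positions with zeros, and apply $L_W$. Thus
\[
L_W(q)=\sum_xL_{q,x}(\kappa(x)).
\]

\begin{lemma}\label{accident}
Let $\Psi$ be a flat of pattern $W$ and size $m$.
\begin{enumerate}
\item For any accidental solutions $q,q'$ of $\Psi$, there is a block $x$ that meets both and such that $L_{q,x}=L_{q',x}$ on $W(x)$.
\item $\Psi$ has only finitely many accidental solutions.
\item Among more than $m^2$ pairwise disjoint accidental solutions of $\Psi$, one lies inside a single block.
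\end{enumerate}
\end{lemma}

\begin{proof}
(1) First, if an accidental solution $q$ meets a block $x$, then $L_{q,x}$ does not vanish on $W(x)$. Otherwise, index their common points by $J$. Then $W(x)^J\sub W_J$, so
\[
|J|\le\dim W(x)^J\le\dim W_J\le|J|.
\]
This forces $J$ to be all of $q$ and all of $x$, and the two patterns to agree. Then $q$ would be planned.

Suppose that $D_x=L_{q,x}-L_{q',x}$ is non-zero on $W(x)$ for every block $x$ that meets $q$ or $q'$. Choose a linear form $\theta$ on $\Q^m$ that vanishes on none of the finitely many spaces $D_x(W(x))$. Then $\sum_x\theta D_x(\kappa(x))=0$ contradicts Lemma \ref{kappa}(2). So $D_x$ vanishes on $W(x)$ for one of these blocks. By the first paragraph, that block meets both solutions.

(2) Fix one accidental solution. Take a finite-dimensional strong subspace of $(V,P)$ containing $\la\Psi\ra$ and the points of all blocks that meet this solution. By (1) and Lemma \ref{allnone}, it contains every accidental solution. It has only finitely many points.

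(3) A fixed solution meets at most $m$ blocks. By (1), we can find a block $x$ and $m+1$ of our solutions that meet $x$ and whose maps $L_{q,x}$ agree on $W(x)$. Suppose that none of them lies inside $x$. Their parts in $x$ are then non-empty proper sets $J_0,\dots,J_m$. These occupy a set $I$ of $\sum|J_i|$ positions of $x$.

For $w\in W(x)$, the common value $L_{q,x}(w)\in\Q^m$ determines the $J_i$-part of $w$ modulo $W_{J_i}$. Hence
\[
\dim W(x)^I\le m+\sum_{i=0}^m(|J_i|-1)<|I|.
\]
This contradicts the definition of a pattern.
\end{proof}

\subsection{Choosing the solutions}

For a flat $\Phi$, let $D(\Phi)$ be the set of points of $P$ that occur
\begin{itemize}
\item in an accidental solution of $\Phi$, or
\item in a tuple $q$ made of distinct points of $P$ and at least one zero, such that $L_{W'}(q)$ has all its coordinates in $\la\Phi\ra$ for some pattern $W'$.
\end{itemize}
By Lemma \ref{allnone}, the points of the second kind lie in every strong subspace containing $\la\Phi\ra$. With Lemma \ref{accident}(2), this shows that $D(\Phi)$ is finite. It is unchanged when $\Phi$ is rearranged.

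We give a flat new solutions only after all the points of $D(\Phi)$ have been decided. Say that $\Phi$ is \emph{ready at $\alpha$} if the following three conditions hold:
\begin{itemize}
\item it has pattern $W_\alpha$, and its parameter is in $Q_\alpha$;
\item its parameter is lexicographically least among its rearrangements of pattern $W_\alpha$;
\item all points of $D(\Phi)$ belong to blocks of level less than $\alpha$.
\end{itemize}
By Lusin--Novikov, the flats ready at $\alpha$ form a Borel set. Every flat has a rearrangement that is ready at infinitely many $\alpha$.

Call a set of blocks \emph{admissible} if, for each member $x$, the flat $\Phi_x$ is ready at the level of $x$, and distinct members of the same level have distinct flats.

\begin{lemma}\label{topblock}
Consider an overflow among the points of an admissible set of blocks. Among the blocks that it meets, there is a unique block $x$ of highest level. Moreover:
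\begin{enumerate}
\item each point of the overflow outside $x$ lies in $D(\Phi_x)$ or in a planned solution of $\Phi_x$;
\item replacing $\kappa(x)$ by a newly adjoined free solution of $\Phi_x$ again gives an overflow.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\Psi$ be the flat of the overflow, and let $W$ be its pattern.

Suppose that some of the solutions are planned. By admissibility, their blocks have distinct levels. Let $x$ be the highest. The accidental solutions lie in $D(\Phi_x)$, so their points have lower level. Both (1) and (2) follow.

Suppose that all the solutions are accidental. By Lemma \ref{accident}(3), one of them, $q_0$, lies inside a block $x$. By Lemma \ref{accident}(1), every solution $q$ meets $x$, and $L_{q,x}=L_{q_0,x}$ on $W(x)$. So replacing $\kappa(x)$ by another tuple satisfying $\Phi_x$ changes all the values $L_W(q)$ by the same amount. This gives (2).

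Let $\tilde q$ be $q$ with the points of $x$ replaced by zeros. Then
\[
L_W(\tilde q)=(L_{q_0,x}-L_{q,x})(\kappa(x)).
\]
The linear map on the right vanishes on $W(x)$, so the coordinates of this value lie in $\la\Phi_x\ra$. Hence the points of $\tilde q$ lie in $D(\Phi_x)$. This gives (1), and shows that these points have lower level than $x$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{counter}]
We choose recursively $G_\delta$ sets $Y_\alpha\sub X_\alpha$ whose union is admissible. Let $C_\alpha$ be the set of points of the blocks in $\bigcup_{\beta<\alpha}Y_\beta$, and let $M_\alpha=(V,C_\alpha)$. We keep $M_\alpha$ free of overflows.

Let $S_\alpha$ be the set of flats $\Phi$ that are ready at $\alpha$ and for which $M_\alpha[\Phi]$ has no overflow. We claim that $S_\alpha$ is Borel. Suppose that $\Phi$ is ready at $\alpha$ and that $M_\alpha[\Phi]$ has an overflow. The overflow involves the free solution. Substitute $\kappa(x)$ for that solution, where $x\in X_\alpha$ and $\Phi_x=\Phi$. By Lemma \ref{topblock}(1), the old points of the overflow lie in $D(\Phi)$ or in planned solutions of $\Phi$ in $M_\alpha$. There are only finitely many such points. So the Borel relation ``is an overflow of $M_\alpha[\Phi]$'' has countable fibers over the ready flats. The claim follows by Lusin--Novikov.

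By \eqref{lift}, choose a $G_\delta$ set $Y_\alpha\sub X_\alpha$ that $x\mapsto\Phi_x$ maps bijectively onto $S_\alpha$. An overflow in $M_{\alpha+1}$ would have its highest block $x$ in $Y_\alpha$. By Lemma \ref{topblock}(2), it would give an overflow in $M_\alpha[\Phi_x]$. This is impossible, so the recursion continues.

Let $C=\bigcup_\alpha C_\alpha$ and $M=(V,C)$. Then $M\in\CK$. Let $\Phi$ be a flat of pattern $W$, rearranged so that it is ready infinitely often. Each time it belongs to $S_\alpha$, it receives a new solution disjoint from the earlier ones. This can happen at most $\mu(W)$ times. So some $M_\alpha[\Phi]$ has an overflow, and hence so does $M[\Phi]$. Thus $M\models T$, and Proposition \ref{theory} applies.

Finally, each entry of $\kappa$ maps the compact set $X_\alpha$ homeomorphically into $V^2$, so it maps $Y_\alpha$ onto a $G_\delta$ set. By Lemma \ref{kappa}(1), these images form a locally finite family. Their union $C$ is therefore $G_\delta$.
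\end{proof}

\subsection{Concluding remarks}

Theorems \ref{main} and \ref{counter} determine how much regularity is needed from the relations. They do not settle which topological groups can be allowed. Finite positive dimension enters through Fact \ref{top}, and connectedness enters mainly in Section \ref{s-poles}. We do not know whether the trichotomy holds for $\Delta^0_2$ expansions of totally disconnected or of infinite-dimensional locally compact groups.

Also, Lemma \ref{kappa} depends on there being only countably many linear forms to consider. So our construction does not produce a proper strongly minimal Borel expansion of the \emph{field} $\C$.

\end{document}
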